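\documentclass{amsart}
\usepackage{amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cpk}{\mathbb{CP}^2}
\newcommand{\cpkk}{\overline{\mathbb{CP}}{}^2}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Braided Symplectic Tori]{The Classification of Braided Symplectic Tori in Rational Elliptic Surfaces}
\author{Claude}
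\date{Autonomous unpublished manuscript}


\begin{abstract}
A braid on $k$ strands whose closure is a knot determines a symplectic torus homologous to $k$ times the multiple fiber of the rational elliptic surface $E(1)_p$. After one blow-up it determines a symplectic torus in a primitive class. We classify both families up to symplectic deformation equivalence: two braids give equivalent tori exactly when they are related by conjugation, inversion and a recabling move. We also show that $\cpk\#n\cpkk$, with any symplectic form, has a primitive class containing infinitely many smoothly inequivalent symplectic tori if and only if $n\geq 10$. This corrects a theorem of Etg\"u and Park.
\end{abstract}

\maketitle

\section{Introduction}

Let $E(1)_p\cong\cpk\#9\cpkk$ be the rational elliptic surface with one fiber $f_p$ of multiplicity $p\geq1$, equipped with a K\"ahler form. Identify a neighborhood of $f_p$ with $S^1\times V$, where $V=S^1\times D^2$, using coordinates $x,y\in\mathbb{R}/\zz$ and $\zeta\in D^2$. Call a braid $\beta\in B_k$ \emph{connected} if its closure $\hat\beta\subset V$ is a knot. Then $T_\beta=S^1\times\hat\beta$ is a symplectic torus in the class $k[f_p]$. Blowing up one of its points gives a symplectic torus $\tilde T_\beta\subset E(1)_p\#\cpkk$ in the primitive class $k[f_p]-[E]$, where $E$ is the exceptional sphere.

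We call two triples $(X,\omega,T)$ and $(X',\omega',T')$ \emph{equivalent} if there is a diffeomorphism $\psi:(X,T)\to(X',T')$ such that $\psi^*\omega'$ is joined to $\omega$ by a path of symplectic forms for which $T$ is symplectic. Symplectically isotopic tori are equivalent.

For coprime integers $l\geq1$ and $q$, let $C_{l,q}\subset V$ be the cable $\{\zeta^l=\epsilon e^{2\pi iqy}\}$, framed by the radial direction. Let $C_{l,q}(\alpha)$ be its satellite whose pattern is the closure of a connected braid $\alpha$, possibly with one strand. A \emph{recabling} replaces $C_{l,q}(\alpha)$ by $C_{l,q'}(\alpha)$. For $l=1$ this is multiplication by a power of the full twist $\theta$. We prove the following classification.

\begin{theorem}\label{thm:main}
For any $p\geq1$ and any connected braids $\beta$ and $\beta'$, the following are equivalent.
\begin{enumerate}
\item The tori $T_\beta$ and $T_{\beta'}$ in $E(1)_p$ are equivalent.
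\item The primitive tori $\tilde T_\beta$ and $\tilde T_{\beta'}$ in $E(1)_p\#\cpkk$ are equivalent.
\item The braids $\beta$ and $\beta'$ are related by conjugations, inversions and recablings.
\end{enumerate}
\end{theorem}

In particular, the torus of a pseudo-Anosov braid determines its conjugacy class modulo $\theta$, up to inversion. The theorem is a symplectic statement, and it separates some tori that are related by a diffeomorphism (Remark~\ref{rem:mirror}). We do not classify the $T_\beta$ up to diffeomorphism, nor do we claim that every symplectic torus in these classes is braided.

The main theorem of Etg\"u and Park \cite{ep} asserts that the primitive class $[f_p]$ itself contains infinitely many non-isotopic symplectic tori when $p>1$, no two of them related by a diffeomorphism. Their construction does not give this. In their notation, the curve $C$ lies on $\partial\nu(B)$ in the class $\mu(B)+m(\lambda(B)-p\mu(B))$, and $\lambda(B)-p\mu(B)$ bounds a normal disk of $f_p$. Thus $C$ is a one-strand braid, and every $S^1\times C$ is isotopic to $f_p$. No other choice of tori can be pairwise inequivalent either, because Li and Mak \cite{lm} showed that all anticanonical symplectic tori in $E(1)$ are equivalent. The correct range for primitive classes is as follows.

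\begin{theorem}\label{thm:ten}
Let $\omega$ be any symplectic form on $\cpk\#n\cpkk$. Some primitive class contains infinitely many $\omega$-symplectic tori, no two of which are related by a self-diffeomorphism of $\cpk\#n\cpkk$, if and only if $n\geq10$.
\end{theorem}

Braided tori were introduced by Fintushel and Stern \cite{fs:fixed}, who found infinite non-isotopic families in the even multiples $4,6,\dots$ of a fiber class. Other multiples were treated in \cite{ep1}, and primitive classes in exotic copies of $E(1)$ in \cite{ep:K} and \cite{vidussi}. These papers distinguish tori by Alexander polynomials, through Seiberg-Witten theory. That method, together with the results of \cite{lm} and \cite{dlw}, is enough for Theorem~\ref{thm:ten}. It cannot give Theorem~\ref{thm:main}, since the polynomial depends only on the Burau matrix of the braid.

We use instead the link formed by many pseudoholomorphic tori in the complement of $T_\beta$. The count of such tori goes back to Taubes \cite{taubes}, and their relation to periodic orbits to Ionel and Parker \cite{ip}. The persistence of periodic orbits under isotopy is due to Asimov and Franks \cite{af}. Linking numbers are used to prevent the cancellation of orbits in \cite{dch}, and positivity of intersections is used to preserve braid types in \cite{am}. Our formula for linking numbers is a variant of Fried's construction \cite{fried}; see also Marty \cite{marty}.

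Section~\ref{sec:family} constructs the equivalences in Theorem~\ref{thm:main}. Section~\ref{sec:alex} splits a braid into periodic and pseudo-Anosov levels and records what the Alexander polynomial detects. In Sections~\ref{sec:linking} and \ref{sec:recover} we recover a pseudo-Anosov braid from the linking numbers of its periodic orbits. Section~\ref{sec:holo} shows that these orbits are symplectic invariants of the torus and completes the classification. Section~\ref{sec:general} treats other 4-manifolds and proves Theorem~\ref{thm:ten}.

Homology has integer coefficients unless others are shown. We regard $V$ as the standard solid torus in $S^3$, where all linking numbers are computed.

\section{Braided Symplectic Tori in $E(1)_p$}\label{sec:family}

Write $X=E(1)_p$ and $F=f_p$. The class $[F]$ is primitive and dual to $c_1(X)$. A \emph{framing} of $F$ is an identification of a tubular neighborhood with $T^2\times D^2$ that respects the orientations of $F$ and its normal bundle. Given a framing and a compact family of forms for which $F$ is symplectic, $T_\beta$ is symplectic for all of them once $\hat\beta$ has been contracted towards the core of $V$. We always assume that this has been done.

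Every framing is isotopic to one in which $\omega$ is a product, and then $S^1\times\hat\beta$ is symplectic for every closed braid. We may arrange that all the $T_\beta$ coincide with $F$ inside one small ball. Blowing up this ball places all the $\tilde T_\beta$ in a single symplectic manifold.

We will use the following case of \cite[Theorem 1.4]{lm}.

\begin{theorem}[Li--Mak]\label{thm:lm}
Let $F\subset X$ and $F'\subset X'$ be symplectic tori dual to the first Chern classes of closed symplectic $4$-manifolds. If some diffeomorphism $X\to X'$ sends $[F]$ to $[F']$, then the two pairs are equivalent.
\end{theorem}

\begin{lemma}\label{lem:framing}
The equivalence class of $(X,T_\beta)$ does not depend on $p$, on the K\"ahler form, or on the framing.
\end{lemma}

\begin{proof}
There is a diffeomorphism $E(1)_p\to E(1)$ sending $[f_p]$ to the fiber class \cite{gs}. By Theorem~\ref{thm:lm} we may therefore take $X$ to be the blow-up of nine distinct points $x_i$ of a smooth plane cubic, and $F$ to be its proper transform. A loop of such configurations gives a self-equivalence of $(X,F)$.

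The monodromy of smooth cubics realizes all of $SL_2(\zz)$ on $H_1(F)$. Moving $x_1$ around a loop in a fixed cubic moves the normal bundle $\mathcal{O}_F(3)\otimes\mathcal{O}_F(-\sum x_i)$ around the corresponding loop in $\mathrm{Pic}^0(F)$. This realizes every change of normal trivialization, since $\pi_1\mathrm{Pic}^0(F)=H^1(F)$. So self-equivalences act transitively on isotopy classes of framings.
\end{proof}

\begin{lemma}\label{lem:moves}
In Theorem~\ref{thm:main}, \textup{(3)} implies \textup{(1)}.
\end{lemma}

\begin{proof}
Conjugation is an isotopy of closed braids. Inversion is the change of framing $(x,y,\zeta)\mapsto(-x,-y,\zeta)$.

For a recabling of $C_{l,q}(\alpha)$ we work in a surface $E(1)_l$ with twelve nodal fibers, as Lemma~\ref{lem:framing} allows. In a suitable framing the fibers near $f_l$ are $\{\zeta^l=\epsilon e^{2\pi i(ax+by)}\}$, where $\gcd(a,b,l)=1$. Changes of framing act on $(a,b)$ by $SL_2(\zz)$ and by translations in $l\zz^2$. Hence $(a,b)$ can be made equal to $(0,q)$ for any $q$ prime to $l$.

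In that framing, $S^1\times C_{l,q}(\alpha)$ is the torus $T_\alpha$ built around a regular fiber $f$, using the normal trivialization given by the fibration and some oriented identification $f\cong T^2$. Only this identification depends on $q$. The monodromy group of the fibration is $SL_2(\zz)$. Carrying $T_\alpha$ along a path of regular fibers therefore gives a symplectic isotopy between the tori for $q$ and $q'$.
\end{proof}

\begin{lemma}\label{lem:blow}
In Theorem~\ref{thm:main}, \textup{(1)} and \textup{(2)} are equivalent.
\end{lemma}

\begin{proof}
A deformation can be blown up along a family of small balls centered on the torus, so (1) implies (2).

Conversely, the sum of the canonical class and $[\tilde T_\beta]$ is $(k-1)[F]$. So (2) implies that the braids have the same number $k$ of strands. The case $k=1$ is trivial, and otherwise the equivalence preserves $[F]$ and $[E]$. Use it to identify the two pairs. Along the path of forms choose tame almost complex structures $J_t$ that preserve the torus and are generic away from it for $0<t<1$. Choose $J_0$ and $J_1$ to make the two given exceptional spheres holomorphic.

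For $0<t<1$ every nonconstant $J_t$-sphere has $c_1\geq1$, so a sphere in the class $[E]$ cannot break. Exceptional spheres are regular and unique in their class. We thus obtain a smooth family $E_t$ joining the two given ones. Each $E_t$ meets the torus once, positively and transversally. Making this intersection orthogonal and blowing down in the family, as in \cite[Section 2]{lm}, gives (1).
\end{proof}

\section{Alexander Polynomials and Seiberg-Witten Invariants}\label{sec:alex}

For an embedded oriented torus $C\subset X$, the vanishing of $H_3(X)$ gives an exact sequence
\[
0\longrightarrow H_1(C)\longrightarrow H_2(X\setminus C)\longrightarrow H_2(X),
\]
whose first map sends a loop to its rim torus. Let $\delta\subset V$ be a connected closed braid, and put $T_\delta=S^1\times\delta$. Let $\rr_\delta$ be the class of $S^1$ times a meridian of $\delta$, and $\ff$ the class of $S^1$ times the longitude of $\partial V$. These two classes are part of a basis of $H_2(X\setminus T_\delta)$. If $\gamma$ is a closed braid with $|\gamma|$ strands, disjoint from $\delta$, then
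\begin{equation}\label{eq:class}
[T_\gamma]=|\gamma|\,\ff+\lk(\gamma,\delta)\,\rr_\delta\quad\text{in }H_2(X\setminus T_\delta).
\end{equation}
For $\delta=\hat\beta$ we write $\rr=\rr_\delta$. Let $\Lambda\subset H_2(X\setminus T_\beta)$ consist of the classes that map to a multiple $j[F]$, and call $j$ the \emph{degree}.

Let $\Delta_\beta(\xi,t)$ be the Alexander polynomial of $\hat\beta$ together with its axis. By \cite{morton} it can be normalized as $\det(I-\xi\,\mathrm{Bur}_\beta(t))$, where $\mathrm{Bur}$ is the reduced Burau representation. In particular
\begin{equation}\label{eq:twist}
\Delta_{\beta\theta^e}(\xi,t)=\Delta_\beta(\xi t^{ek},t).
\end{equation}
We regard $\Delta_\beta(\ff,\rr)$ as an element of the group ring $\zz[\Lambda]$.

\begin{lemma}\label{lem:sw}
An equivalence from $T_\beta$ to $T_{\beta'}$ carries $\Delta_\beta(\ff,\rr)$ to $\Delta_{\beta'}(\ff',\rr')$.
\end{lemma}

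\begin{proof}
Let $Y_\beta=X\#_{T_\beta=f}E(1)$. Every orientation-preserving diffeomorphism of the boundary of $E(1)\setminus\nu f$ extends to the interior \cite[Section 8.3]{gs}. Hence the equivalence induces a diffeomorphism $Y_\beta\to Y_{\beta'}$. For the same reason $Y_\beta$ is the link surgery manifold of $\hat\beta$ and its axis, with two copies of $E(1)$. By \cite{fs:knots},
\begin{equation}\label{eq:sw}
SW_{Y_\beta}=\Delta_\beta(\ff^2,\rr^2)
\end{equation}
up to a sign and a monomial. The map $H_2(X\setminus T_\beta)\to H_2(Y_\beta)$ is injective by Mayer-Vietoris, because $H_2(T^3)\to H_2(E(1)\setminus\nu f)$ is injective. So the two polynomials agree up to a unit. The part of lowest degree is $1$ in both, so they are equal.
\end{proof}

Suppose $k\geq2$. Repeated Nielsen-Thurston reduction gives solid tori $V=V_0\supset V_1\supset\dots\supset V_r$ such that $\hat\beta$ is the core of $V_r$. The core of $V_i$ is the closure in $V_{i-1}$ of a connected braid $\beta_i$, on $k_i\geq2$ strands, that is periodic or pseudo-Anosov. We identify $V_{i-1}$ with $V$ by its zero framing in $S^3$. This identification preserves linking numbers.

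We fix such a decomposition and call the $\beta_i$ the \emph{levels} of $\beta$. Their conjugacy classes determine that of $\beta$. Put $d_0=1$ and $d_i=k_1\cdots k_i$. The longitude of $V_{i-1}$ and the meridian of $V_i$ give the classes
\[
\ff_i=d_{i-1}\ff,\qquad \rr_i=(k/d_i)\,\rr .
\]
The splicing formula \cite{en} reads
\begin{equation}\label{eq:splice}
\Delta_\beta(\ff,\rr)=\prod_{i=1}^r\Delta_{\beta_i}(\ff_i,\rr_i).
\end{equation}
A periodic level is a cable $C_{k_i,q_i}$. Its factor is $(1-u_i^{k_i})/(1-u_i)$, where $u_i\in\Lambda$ is the class $\ff_i+q_i\rr_i$.

\section{Linking Numbers of Periodic Orbits}\label{sec:linking}

In this section and the next, $\alpha\in B_m$ is a connected pseudo-Anosov braid, so $m\geq3$, and $k$ is a fixed multiple of $m$. Let $\phi$ be its pseudo-Anosov representative on $S^2=\mathbb{C}\cup\{\infty\}$, and $P$ the orbit of the $m$ punctures. The points of $P\cup\{\infty\}$ and the singularities of the invariant foliations are called \emph{singular}. We use the flat metric in which $\phi$ multiplies horizontal lengths by $\lambda>1$ and vertical lengths by $\lambda^{-1}$. Recall from \cite{flp} that the foliations are minimal and uniquely ergodic, and that a pseudo-Anosov map without one-pronged singularities is expansive.

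The braid $\alpha$ identifies the mapping torus of $\phi|_{\mathbb C}$ with the interior of $V$. A periodic orbit $\gamma$ of period $|\gamma|$ thus becomes a closed braid. Put $\mu(\gamma)=\lk(\gamma,P)$. Fix an integer $n_0$ larger than $k$ and than the number of singular points.

\begin{definition}
A periodic orbit $\gamma$ is \emph{good} if $|\gamma|$ is a prime $\geq n_0$ and $\mu(\gamma)$ is divisible neither by $|\gamma|$ nor by $m$. The set of good orbits is $\cO$. The group of finite integer combinations $\sum c_\gamma\gamma$ of good orbits with $\sum c_\gamma|\gamma|=0$ is $\cZ$.
\end{definition}

A \emph{rectangle} is an embedded Euclidean rectangle, free of singular points, with horizontal and vertical sides of length at most $1$. A \emph{connection} of time $t$ from $R$ to $R^*$ is a subrectangle of $R$ of full height that $\phi^t$ maps onto a subrectangle of $R^*$ of full width. Connections can be composed. A connection of time $t>0$ from $R$ to itself contains exactly one fixed point of $\phi^t$.

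Let $I_1,I_2$ be disjoint connections of time $t$ from $R$ to $R^*$, and let $I_1^*,I_2^*$ be disjoint connections of time $t^*$ from $R^*$ to $R$. Let $x_{ij}\in R$ be the fixed point of $I_i$ followed by $I^*_j$, and $\gamma_{ij}$ its orbit, traversed for time $t+t^*$. The quadrilateral $\Pi=x_{11}x_{21}x_{22}x_{12}$ in $R$ is embedded, because its opposite sides lie in disjoint strips. So is the quadrilateral $\Pi^*\subset R^*$ with vertices $x_{ij}^*=\phi^t(x_{ij})$. Let $o(\Pi),o(\Pi^*)=\pm1$ be their orientations.

\begin{lemma}\label{lem:four}
Let $z=\gamma_{11}-\gamma_{12}-\gamma_{21}+\gamma_{22}$. For every periodic orbit $\delta$ other than the $\gamma_{ij}$,
\[
\lk(z,\delta)=o(\Pi^*)\,\#(\delta\cap\Pi^*)-o(\Pi)\,\#(\delta\cap\Pi),
\]
where a point on the boundary of a quadrilateral is counted once or not at all.
\end{lemma}

\begin{proof}
The segment $[x_{i1},x_{i2}]\subset I_i$ flows in time $t$ to $[x^*_{i1},x^*_{i2}]$. The segment $[x^*_{1j},x^*_{2j}]\subset I_j^*$ flows in time $t^*$ to $[x_{1j},x_{2j}]$. Bend these four segments slightly so that they miss $\delta$. The four bands that they sweep out then miss $\delta$ too. Their alternating sum has boundary $z+\partial\Pi-\partial\Pi^*$.
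\end{proof}

Let $\tilde S\to S^2$ be the cyclic branched cover of degree $9k$ defined by the total winding number about $P$. It is branched over every point of $P\cup\{\infty\}$, so lifts of $\phi$ are expansive. Choose a lift $\tilde\phi$ and a generator $\tau$ of the deck group so that
\begin{equation}\label{eq:deck}
\tilde\phi^{|\gamma|}(\tilde x)=\tau^{\mu(\gamma)}(\tilde x)
\end{equation}
whenever $\tilde x$ lies over a nonsingular periodic orbit $\gamma$. Given a rectangle $R$ in $\tilde S$, we have three ways of producing connections.

\smallskip
\emph{Mixing.} There is a constant $C$ such that every rectangle of width $w$ has a connection to $R$ of each time $t\geq C-\log_\lambda w$. Indeed, by minimality every sufficiently long horizontal segment crosses the middle third of $R$. Likewise, every rectangle of height $h$ receives a connection from $R$ of each time $t\geq C-\log_\lambda h$.

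\smallskip
\emph{Lingering.} Let $c$ be a nonsingular periodic point and $R_c$ a small square centered at $c$. Go from $R$ to the top third of $R_c$ in bounded time, iterate the connection from $R_c$ to itself that contains $c$, and return from the right third of $R_c$ to $R$ in bounded time. This gives a connection from $R$ to itself of any large time $t$. Since $\phi$ is linear near the orbit of $c$, any orbit segment through this connection has a point whose two coordinates in $R_c$ are both comparable to $\lambda^{-t/2}$. In $S^2$, the distance from this point to the other points of the same passage near $c$ is at least a constant times $\lambda^{-t/2}$.

\smallskip
\emph{Steering.} Fix connections of a common time $t_0$ from $R$ to each $\tau^eR$, and insert one of them into a closed chain of connections in $S^2$. By \eqref{eq:deck}, nine of the choices give $\mu$ a prescribed residue modulo $k$. Since $\mu$ is additive over the chain, the nine values of $\mu$ differ by nonzero bounded amounts. They are therefore distinct modulo any large prime.

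\smallskip
Let $\cS_n$ be the set of good orbits $\gamma$ of period $n$ that have an \emph{isolated point}, meaning the center $x\in\gamma$ of a square of side $\lambda^{-n/9}$ containing no other point of $\gamma$. Write $\frac13Q$ for the open rectangle concentric with $Q$ whose sides are a third as long.

\begin{lemma}\label{lem:test}
Fix a rectangle $R^*$. The following holds for all large primes $n$. Let $Q$ be a rectangle of area at least $\lambda^{-3n/4}$, let $\gamma,\gamma'$ be nonsingular orbits of period at most $n$, and let $e$ be an integer not divisible by $m$. Then there is a cycle $z$ as in Lemma~\ref{lem:four} such that:
\begin{enumerate}
\item each $\gamma_{ij}$ lies in $\cS_n$, with $\mu(\gamma_{ij})\equiv e\pmod k$ and $\mu(\gamma_{ij})\neq\mu(\gamma)$;
\item $\frac13Q\subset\Pi\subset Q$, and $\Pi^*\subset R^*$ is disjoint from $\gamma\cup\gamma'$.
\end{enumerate}
\end{lemma}

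\begin{proof}
Lift $Q$ and $R^*$ to $\tilde S$. By mixing, choose connections of time $t_1$ from the left and right thirds of $Q$ to $R^*$, and connections of time $t_2$ from $R^*$ to the bottom and top thirds of $Q$. The bound on the area allows $t_1+t_2=\lfloor4n/5\rfloor$. Choose one orbit segment through each of these four connections.

Fix, independently of $n$, six hundred nonsingular periodic orbits and an $\eta>0$ such that their $2\eta$-neighborhoods are disjoint. At least one of these neighborhoods contains at most one percent of the points of each of $\gamma$, $\gamma'$ and the four segments. Let $c$ be a point of the corresponding orbit. Between the two pairs of connections insert a connection lingering at $c$, followed by a steering connection, so that the total time is $n$. The lingering time is $n/5+O(1)$.

Consider the nine steering connections that give $\mu\equiv e\pmod k$. For each $(i,j)$, at most one of them makes $\mu(\gamma_{ij})$ divisible by $n$, and at most one makes it equal to $\mu(\gamma)$. Use one that does neither for any $(i,j)$. As $n\nmid\mu(\gamma_{ij})$, the period of $\gamma_{ij}$ is exactly $n$, and $\gamma_{ij}$ is good.

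A point within $\lambda^{-n/20}$ of $c$ has $n/20-O(1)$ successors, and as many predecessors, within $\eta$ of the orbit of $c$. Two orbit segments through the same connection are $\eta$-close except for $O(1)$ steps. By the choice of $c$, there is thus no such point on $\gamma$ or $\gamma'$, and none on $\gamma_{ij}$ outside its lingering passage. That passage has a point at distance $O(\lambda^{-n/10})$ from $c$, separated from its other points by a constant times $\lambda^{-n/10}$. This point is isolated. Finally, $\Pi^*$ lies in the lingering connection. Each of its points has an iterate within $O(\lambda^{-n/10})$ of $c$, so it misses $\gamma\cup\gamma'$.
\end{proof}

\begin{corollary}\label{cor:bump}
Let $U$ be a neighborhood of a nonsingular point $y$. There are a smaller neighborhood $U'$ and a cycle $z\in\cZ$, made of four orbits of arbitrarily large period, such that
\[
|\lk(z,\delta)-\#(\delta\cap U')|\leq\#(\delta\cap(U\setminus U'))
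\]
for every other periodic orbit $\delta$. We call $z$ a \emph{bump} at $y$.
\end{corollary}

\begin{proof}
Take $Q$ and $R^*$ disjoint in $U$, with $Q$ centered at $y$. Put $U'=\frac13Q$ and adjust the sign of $z$.
\end{proof}

\begin{lemma}\label{lem:separate}
Let $\cA\subset\cO$ be finite, $n$ a sufficiently large prime, and $\gamma\in\cA\cup\cS_n$. Consider integer combinations $z$ of those orbits in $\cS_n$ whose $\mu$ differs from $\mu(\gamma)$.
\begin{enumerate}
\item Some such $z$ has $\lk(z,\gamma)=\pm1$.
\item If $\gamma'\neq\gamma$ has the same period and the same $\mu$ as $\gamma$, then some such $z$ has $\lk(z,\gamma)\neq\lk(z,\gamma')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma\in\cA$, apply Lemma~\ref{lem:test} to a fixed square centered on $\gamma$ that contains no other point of period $|\gamma|$. This gives both claims.

For $\gamma\in\cS_n$, apply it to the square $Q$ about an isolated point $x$. This gives (1). Suppose that (2) fails. Then $\gamma'$ has at most one point in $\frac13Q$. Apply the lemma also to the two rectangles centered at $x$ with sides $\frac14\lambda^{-n/9}$ and $\lambda^{-3n/5}$. This is allowed because $\frac19+\frac35<\frac34$. The orbit $\gamma'$ must meet both rectangles. Hence its only point $x'$ in $\frac13Q$ is within $\lambda^{-3n/5}$ of $x$.

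Take nearby lifts of $x$ and $x'$ to $\tilde S$. Their images under $\tilde\phi^t$ are within $\lambda^{-n/10}$ of each other for $|t|\leq n/2$. By \eqref{eq:deck}, $\tilde\phi^n$ acts on both lifted orbits as the same isometry, so this bound holds for all $t$. Expansiveness gives $x=x'$, a contradiction.
\end{proof}

\section{Recovering a Pseudo-Anosov Braid}\label{sec:recover}

Let $\alpha'\in B_m$ be a second connected pseudo-Anosov braid, with primed data and the same $n_0$.

\begin{theorem}\label{thm:rigid}
Let $\Psi:\cO\to\cO'$ be a period-preserving bijection such that
\[
\lk(\Psi z,P')=\lk(z,P),\qquad |\lk(\Psi z,\Psi\delta)|=|\lk(z,\delta)|
\]
for all $z\in\cZ$ and all $\delta\in\cO$ not occurring in $z$. Then $\Psi$ is induced by a homeomorphism $\Theta:(S^2,P,\infty)\to(S^2,P',\infty)$. Either $\Theta$ preserves orientation and conjugates $\phi$ to $\phi'$, or it reverses orientation and conjugates $\phi$ to $\phi'^{-1}$.
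\end{theorem}

Two linear functionals with the same absolute value agree up to sign. So there are signs $\varepsilon(\delta)$ with $\lk(\Psi z,\Psi\delta)=\varepsilon(\delta)\lk(z,\delta)$.

Call a pair of good orbits $a,b$ \emph{admissible} if their periods, denoted $p$ and $q$ in this section, are distinct and $D=q\mu(a)-p\mu(b)$ is prime to $m$. This holds if $p\neq q$, $\mu(a)\equiv p$ and $\mu(b)\equiv2q$ modulo $m$. By Lemma~\ref{lem:test} we can therefore fix an admissible pair $a,b$ with periods as large as we please, such that every rectangle meets orbits $\delta$ of arbitrarily large period with $a,\delta$ admissible. The pair $a'=\Psi a$, $b'=\Psi b$ is also admissible, since $D=\lk(qa-pb,P)$.

A \emph{connecting orbit} is a nonperiodic orbit asymptotic to $a$ or $b$ in each direction of time. A \emph{circuit} is a finite cyclic sequence of connecting orbits, each starting where the previous one ends, that visits both $a$ and $b$. Periodic orbits $\gamma_\nu$ \emph{follow} a circuit if they consist of pieces converging to its terms, separated by stays near $a$ or $b$ whose lengths tend to infinity. The terms give connections between small squares centered on $a\cup b$. So there is exactly one such periodic orbit for each choice of sufficiently many turns in each stay. Let $i_\nu$ and $j_\nu$ count the turns around $a$ and $b$. Then
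\begin{equation}\label{eq:turns}
|\gamma_\nu|-i_\nu p-j_\nu q\quad\text{and}\quad\lk(\gamma_\nu-i_\nu a-j_\nu b,\delta)\quad\text{are eventually constant}
\end{equation}
for each periodic orbit $\delta\neq a,b$, including $P$.

Every circuit is followed by good orbits. Indeed, as $D$ is prime to $m$, we can choose $i,j$ modulo $m$ so that the period and $\mu$ are both $1$ modulo $m$. Choose a large $i$ for which the period is prime to $q$. By Dirichlet's theorem there is a much larger $j$ for which the period is prime. The ratio of $\mu$ to the period is then close to $\mu(b)/q$, so it is not an integer.

\begin{lemma}\label{lem:follow}
If good orbits $\gamma_\nu$ follow a circuit for an admissible pair $a,b$, then a subsequence of $\Psi\gamma_\nu$ follows a circuit for $a',b'$. Its numbers of turns are $i_\nu+O(1)$ and $j_\nu+O(1)$. Moreover $\varepsilon(\gamma_\nu)=\varepsilon(a)=\varepsilon(b)$ for large $\nu$.
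\end{lemma}

\begin{proof}
Take disjoint small neighborhoods $U_y$ of the points $y\in a'\cup b'$, and a bump $z'$ at some $y\in a'$. Then $\lk(z',a')=1$ and $\lk(z',b')=0$. Applying \eqref{eq:turns} to the orbits in $\Psi^{-1}z'$ gives
\begin{equation}\label{eq:mass}
\lk(z',\Psi\gamma_\nu)=\varepsilon(\gamma_\nu)\varepsilon(a)\,i_\nu+O(1).
\end{equation}
So $\Psi\gamma_\nu$ has at least $i_\nu-O(1)$ points in $U_y$. For $y\in b'$ it has at least $j_\nu-O(1)$. Its period is $i_\nu p+j_\nu q+O(1)$, so only boundedly many of its points lie outside $\bigcup U_y$. This holds for arbitrarily small $U_y$. Hence the left side of \eqref{eq:mass} is eventually positive, which proves the claim about signs.

Pass to a subsequence along which the outside points converge, and the time gaps between them are constant or tend to infinity. A half-orbit that stays close to $a'$ or $b'$ is asymptotic to it. So the limits form a circuit.
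\end{proof}

Write $\varepsilon=\varepsilon(a)$. Choose base points $a_0\in a$ and $b_0\in b$, and similarly in $a'$ and $b'$. With $W^u$ and $W^s$ denoting horizontal and vertical leaves, put
\[
H=W^u(a_0)\cap W^s(b_0),\qquad G=W^u(b_0)\cap W^s(a_0).
\]
Each orbit from $a$ to $b$ meets $H$ in exactly one $\phi^{pq}$-orbit, and likewise for $G$. For $h\in H$, $g\in G$ and large $i,j$, let $\gamma(h,g;i,j)$ be the periodic orbit that runs from near $g$ to near $h$ in $ip$ steps along $a$, and returns in $jq$ steps along $b$. Thus
\begin{equation}\label{eq:shift}
\gamma(\phi^{pq}h,g;i+q,j-p)=\gamma(h,g;i,j)=\gamma(h,\phi^{pq}g;i-q,j+p).
\end{equation}
Let $w_{h,g}(\delta)$ be the total winding number about the points of $\delta$ of the loop $a_0\to h\to b_0\to g\to a_0$ along the four leaves. These leaves and their iterates miss every periodic orbit $\delta\neq a,b$. Sliding along them shows that, for large $i$ and $j$,
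\begin{equation}\label{eq:w}
\lk(\gamma(h,g;i,j)-ia-jb,\delta)=w_{h,g}(\delta).
\end{equation}

\begin{lemma}\label{lem:hetero}
After possibly replacing $\phi'$ by its inverse, there are bijections $h\mapsto h'$ from $H$ to $H'$ and $g\mapsto g'$ from $G$ to $G'$, commuting with the $pq$-th iterates, such that
\[
\Psi\gamma(h,g;i,j)=\gamma(h',g';i,j)
\]
whenever $i,j$ are large and $\gamma(h,g;i,j)$ is good.
\end{lemma}

\begin{proof}
Let $\cZ_1\subset\cZ$ consist of the cycles not involving $a$ or $b$, and $\cZ_0\subset\cZ_1$ of those that link both $a$ and $b$ zero times. A circuit defines the functional $z\mapsto\lim\lk(z,\gamma_\nu)$ on $\cZ_0$. This functional depends linearly on the formal sum of the terms of the circuit, since it only sees a homology class modulo $a$ and $b$. Bumps at points of connecting orbits show that it determines the formal sum. So we identify circuits with their sums. By Lemma~\ref{lem:follow} for $\Psi$ and $\Psi^{-1}$, we get a bijection between the circuits of $\phi$ and of $\phi'$ that respects linear relations.

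Write the image of a two-term circuit $h+g$ as $h'+g'+c'$, where $h'+g'$ is a circuit and $c'\geq0$. Then $h'+g'+Nc'$ is a circuit for all $N\geq0$. Its preimage has the form $c_0+Nc$, where $c_0$ is a circuit, so $c\geq0$. Since $h+g=c_0+c$, we get $c=0$ and $c'=0$. Thus two-term circuits correspond to two-term circuits.

Two such circuits share a term exactly when their sum splits into two-term circuits in only one way. This relation is therefore preserved. Its maximal cliques are the rows and columns of $(H/\phi^{pq})\times(G/\phi^{pq})$. Hence our bijection is a product of two bijections, possibly exchanging the factors. If it exchanges them, replace $\phi'$ by its inverse. This changes the sign of all primed linking numbers.

Now fix $h,g$ and any sequence of good orbits $\gamma(h,g;i,j)$ with $i,j\to\infty$. Along a subsequence, their images are $\gamma(h',g';i',j')$ with $i'-i$ constant and $i'p+j'q=ip+jq$. By \eqref{eq:shift} we can choose $h'$ so that $(i',j')=(i,j)$. Then \eqref{eq:w} gives
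\begin{equation}\label{eq:ww}
w_{h',g'}\circ\Psi=\varepsilon\,w_{h,g}\quad\text{on }\cZ_1 .
\end{equation}
Applying $\phi^{pq}$ to just one of $h,g$ changes $w_{h,g}$ by the nonzero functional $\mp\lk(\cdot,qa-pb)$. So \eqref{eq:ww} determines $(h',g')$ up to the simultaneous action of $\phi'^{pq}$, independently of the sequence. That action does not change $\gamma(h',g';i,j)$.

Fix one corresponding pair $(h_0,g_0)$, $(h_0',g_0')$. Define $h'$ and $g'$ by requiring $(h,g_0)$ to correspond to $(h',g_0')$ and $(h_0,g)$ to $(h_0',g')$. As $w_{h,g}=w_{h,g_0}+w_{h_0,g}-w_{h_0,g_0}$, the pair $(h,g)$ corresponds to $(h',g')$. Equivariance follows from \eqref{eq:ww}.
\end{proof}

\begin{lemma}\label{lem:order}
The bijection $H\to H'$ is monotone along $W^u(a_0)$ and along $W^s(b_0)$.
\end{lemma}

\begin{proof}
We take $i\equiv0$ and $j\equiv1$ modulo $2m$ throughout. By \eqref{eq:w}, the residue of $\mu(\gamma(h,g;i,j))$ modulo $m$ has the form $c(h)+c(g)$. Applying $\phi^{pq}$ changes $c$ by $\mp D$. So $c$ takes every value infinitely often on both $H$ and $G$.

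Orient the leaves. For $h_1\neq h_2$, let $\sigma(h_1,h_2)=\pm1$ record whether their order along $W^u(a_0)$ is preserved. Define $\sigma(g_1,g_2)$ in the same way along $W^s(a_0)$. We claim that $\sigma(h_1,h_2)\sigma(g_1,g_2)$ has a fixed value whenever all four sums $c(h_s)+c(g_t)$ are nonzero.

Fix a large $i$ prime to $q$, and let $j\to\infty$ with $ip+jq$ prime. The four orbits $\gamma(h_s,g_t;i,j)$ are eventually good. They form a cycle $z$ as in Lemma~\ref{lem:four}, with $R$ and $R^*$ small squares at $a_0$ and $b_0$. We keep the connections through $h_1,h_2$ fixed and put the growing stay into the connections through $g_1,g_2$. Then $\Pi^*$ shrinks into $W^s(b_0)$, while $\Pi$ contains a fixed open set. As the parity of $i$ is fixed, $o(\Pi)$ is a fixed sign times the product of the signs of the orders of $h_1,h_2$ and of $g_1,g_2$. By Lemma~\ref{lem:hetero}, the same description applies to $\Psi z$ and its quadrilateral $\Pi'$.

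Choose an orbit $\delta\neq b$ meeting the fixed open set, with $a,\delta$ admissible. For large $j$, Lemma~\ref{lem:four} shows that $\lk(z,\delta)$ is a positive multiple of $-o(\Pi)$, and $\lk(\Psi z,\Psi\delta)$ is a nonnegative multiple of $-o(\Pi')$. Since $\varepsilon(\delta)=\varepsilon$ by Lemma~\ref{lem:follow}, we get $o(\Pi')=\varepsilon\,o(\Pi)$. This proves the claim.

For each residue $e$, choose a pair $G_e$ of points of $G$ with $c=-e$. As $m\geq3$, any two residues $e,e'$ are avoided by some pair in $H$, so $\sigma(G_e)=\sigma(G_{e'})$. Every pair in $H$ avoids some residue, so $\sigma$ is constant on pairs in $H$. For $W^s(b_0)$, argue in the same way with a large $j$ prime to $p$ fixed and $i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The set $H$ is dense in both of its leaves. So $h\mapsto h'$ extends to homeomorphisms $W^u(a_0)\to W^u(a_0')$ and $W^s(b_0)\to W^s(b_0')$. By unique ergodicity, the ratio of the lengths of two segments of one leaf is the limiting ratio of the numbers of times that the other leaf crosses them. Hence each homeomorphism multiplies lengths by a constant.

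Put $W=W^u(a_0)\cup W^s(b_0)$. Any path between points of $W$ can be approximated by a staircase in $W$ at most twice as long. So the bijection $W\to W'$ is bi-Lipschitz for the flat metrics. It extends to a homeomorphism $\Theta$ of $S^2$ that matches the foliations, scales their measures by constants, and conjugates $\phi^{pq}$ to $\phi'^{pq}$.

It follows that $\phi_1=\Theta^{-1}\phi'\Theta$ equals $\rho\phi$, where $\rho$ lies in the finite group $\Gamma$ of isometries preserving both foliations. This group is normalized by $\phi$. Hence $\phi_1^N=\phi^N$ for $N=|\Gamma|\,|\mathrm{Aut}\,\Gamma|$. We may assume that $p$ and $q$ were chosen larger than $N$. Since also $\phi_1^{pq}=\phi^{pq}$, we get $\phi_1=\phi$.

Every closed polygon in $W$ is, as a chain, an integer combination of differences of the loops defining $w_{h,g_0}$. Let $\delta$ be $P$ or a good orbit other than $a,b$, and put $\Psi P=P'$. By \eqref{eq:w} and Lemma~\ref{lem:hetero}, the winding number of the polygon about $\delta$ agrees up to sign with that of its image about $\Psi\delta$. A small polygon around a point $y$ has winding number $\pm m$ about $P$ exactly when $y=\infty$. So $\Theta(\infty)=\infty$. For $y\neq\infty$ it has winding number $\pm1$ about $\delta$ exactly when $y\in\delta$. So $\Theta(\delta)=\Psi\delta$. The same holds for $a$ and $b$, since $a_0$ and $b_0$ are the only periodic points on their leaves.

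The sign for $\delta=P$ is $+1$ if we did not invert $\phi'$, and $-1$ if we did. This sign is the degree of $\Theta$.
\end{proof}

\section{Inequivalence: Links of Holomorphic Tori}\label{sec:holo}

Suppose that $T_\beta$ and $T_{\beta'}$ are equivalent. As $[F]$ is primitive, the braids have the same number $k$ of strands and the equivalence preserves $[F]$. We may assume $k\geq2$. Use the equivalence to identify the two pairs with a single pair $(X,T)$, carrying a path of forms $\omega_t$, $0\leq t\leq1$.

Represent each level $\beta_i$ by a pseudo-Anosov map or a rotation $\phi_i$ of $S^2$, with punctures $P_i$. For a rotation the singular set is $P_i\cup\{\infty\}$. Do the same for $\beta'$, and choose $n_0$ large enough for all these maps. Fix a divisor $d<k$ of $k$ and a finite set $\cP$ of primes $\geq n_0$.

\begin{definition}
An oriented embedded torus $C\subset X\setminus T$ is \emph{good} if $[C]=dn[F]$ for some $n\in\cP$, its class in $H_2(X\setminus T)$ is not divisible by $n$, and the class of $T$ in $H_2(X\setminus C)$ is not divisible by $k/d$.
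\end{definition}

Goodness is preserved by isotopy in $X\setminus T$. Let $\cM(J)$ denote the set of good $J$-holomorphic tori. They are pairwise disjoint, by positivity of intersections.

\begin{lemma}\label{lem:model}
Let $i$ be the index with $d_{i-1}\mid d$ and $d_i\nmid d$. There is an $\omega_0$-tame $J_0$, making $T$ holomorphic, with the following properties.
\begin{enumerate}
\item A connected $J_0$-curve in a multiple of $[F]$ either is supported on one embedded torus, or misses a fixed tubular neighborhood of $F$ containing $T$.
\item The set $\cM(J_0)$ is finite and consists of regular tori $T_\gamma$, where $\gamma\subset V_{i-1}\setminus V_i$ is a periodic orbit of $\phi_i$. It is empty if $\beta_i$ is periodic.
\item If $\beta_i$ is pseudo-Anosov and $d=d_{i-1}$, these $\gamma$ are exactly the good orbits of $\phi_i$ with period in $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
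By Moser's theorem we can change each $\phi_j$, in arbitrarily small disks about its singular points, to an area-preserving diffeomorphism $\psi_j$ such that $\psi_j$ is the identity near $\infty$ and $\psi_j^{k_j}$ is the identity near $P_j$. Regard $\psi_j$ as a compactly supported map of a disk. Compose $\psi_1$ with a copy of $\psi_2$ supported near one point of $P_1$, and continue in the same way. Twists near the boundaries of the disks correct the framings. We obtain the time-one map of a compactly supported Hamiltonian vector field $v_y$ on $D^2$, periodic in $y$. After an isotopy of closed braids, the flow of $\partial_y+v_y$ preserves the $V_j$ and has $\hat\beta$ as an orbit.

Use a framing in which $\omega_0$ is a product. Let $J_0$ be standard on the disks, and put $J_0\partial_x=\partial_y+v_y$. After contracting the picture towards the core, $v_y$ is small and $J_0$ is tame. Extend it to a tame structure on $X$.

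The boundary of $T^2\times D^2$ is foliated by holomorphic tori in the class $[F]$. By positivity of intersections, a connected curve in a multiple of $[F]$ lies in the interior of $T^2\times D^2$ or misses it. Let $dA$ be the area form of the disk and $K$ the Hamiltonian, with its sign chosen so that $\Omega=dA+dy\wedge dK$ has kernel spanned by $\partial_x$ and $\partial_y+v_y$. The form $\Omega$ is exact, and it is positive on every complex line except its kernel. So a closed connected curve in the interior is supported on $T_\gamma$ for a closed orbit $\gamma$. This proves (1).

The normal Cauchy-Riemann operator of $T_\gamma$ is $\partial_x+A$, where $A$ is the self-adjoint asymptotic operator of $\gamma$. Since $\|(\partial_x+A)\xi\|^2=\|\partial_x\xi\|^2+\|A\xi\|^2$ and the index is zero, $T_\gamma$ is regular when $\gamma$ is nondegenerate.

A torus outside the neighborhood is not good, because $[T]$ is divisible by $k$ in its complement. By \eqref{eq:class}, $T_\gamma$ is good exactly when $\gamma$ has $dn$ strands and $\lk(\gamma,\hat\beta)$ is divisible by neither $n$ nor $k/d$. Such an orbit cannot lie in or near $V_i$, since $d_i\nmid dn$. It cannot lie outside $V_{i-1}$ or near $\partial V_{i-1}$, where linking numbers with $\hat\beta$ are multiples of $k/d_{i-1}$.

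The periods in question are bounded. If the disks were small enough, an orbit of such a period that enters one of them stays near the corresponding singular orbit, and no nonsingular orbit of $\phi_i$ of such a period enters them. Near a singular orbit other than $P_i$ or $\infty$, the orbit is homologous to a multiple of that singular orbit. The multiple is divisible by $n$ because $n\geq n_0$, so the torus is not good.

Only the nonsingular orbits of $\phi_i$ of period $nd/d_{i-1}$ remain. A rotation has none. For a pseudo-Anosov map they are hyperbolic, and $\lk(\gamma,\hat\beta)=(k/d_i)\mu(\gamma)$. This gives (2) and (3).
\end{proof}

Let $J_1$ be the corresponding structure for $\beta'$. By a \emph{collection} we mean a finite set of disjoint good tori. Two members are \emph{twins} if they are isotopic in the complement of $T$ and the other members. A nonempty subset is a \emph{multiple cluster} if there is an integer $e>1$ with the following property: whenever $C$ is $T$ or a member outside the subset, all members of the subset have the same class in $H_2(X\setminus C)$, and this class is divisible by $e$. A collection is \emph{reduced} if it has no twins and no multiple clusters. A \emph{reduction} of a collection is the result of deleting pairs of twins and multiple clusters, one at a time, until it is reduced.

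\begin{lemma}\label{lem:reduce}
Any reduction of $\cM(J_0)$ is isotopic in $X\setminus T$ to any reduction of $\cM(J_1)$.
\end{lemma}

\begin{proof}
Join $J_0$ to $J_1$ by $\omega_t$-tame structures $J_t$ that make $T$ holomorphic and are generic away from $T$ for $0<t<1$. By standard transversality \cite{ms}, the parametrized moduli spaces of simple curves other than $T$, and of finite sets of distinct such curves, are manifolds of the expected dimension. In particular, for $0<t<1$ simple spheres have $c_1\geq1$ and simple tori have $c_1\geq0$.

Consider a Gromov limit of good $J_t$-tori. Its total Chern number is zero. So for $0<t<1$ it has no spherical components, and it is an $e$-fold cover of a simple torus, which is embedded by the adjunction formula. For $t=0,1$ the same conclusion follows from Lemma~\ref{lem:model}(1). The underlying torus is not $T$, since $k\nmid dn$, so it is disjoint from $T$. Goodness gives $n\nmid e$, and hence $e\mid d$.

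Let $\cR$ be a reduced collection. The pairs $(t,\mathcal L)$, where $\mathcal L\subset\cM(J_t)$ is isotopic to $\cR$, form a 1-manifold with boundary over $t=0,1$. We show that it is compact. Take a sequence in which all members converge. Their underlying limit tori are equal or disjoint.

Suppose that one member converges to an $e$-fold cover of $C$ with $e>1$. The class $[C]$ determines $n$ and $e$. So the members converging to covers of $C$ eventually form a multiple cluster, which is impossible.

Suppose that several members converge with multiplicity one to the same torus $C$. Then $C$ is a critical point of $t$ on the 1-dimensional moduli space of single tori. The tangent vector there is a nonzero solution of the normal Cauchy-Riemann equation. Its zeros count positively and the normal bundle has degree zero, so it has no zeros. Thus a short arc of the moduli space sweeps out an embedded $T^2\times[0,1]$. Two members adjacent on this arc are twins, which is again impossible. This proves compactness.

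Hence the number of subsets isotopic to $\cR$ has the same parity in $\cM(J_0)$ and $\cM(J_1)$. This parity is also unchanged by each step of a reduction. Indeed, a copy of $\cR$ cannot meet a multiple cluster and cannot contain both of two twins, while the copies containing one twin are in bijection with those containing the other.

Now let $\cR_0$ and $\cR_1$ be the two reductions. The number of copies of $\cR_0$ in $\cR_0$ is one. So the number of copies in $\cR_1$ is odd. By symmetry $\cR_0$ contains a copy of $\cR_1$, and therefore the two are isotopic.
\end{proof}

\begin{lemma}\label{lem:match}
If $\beta_i$ is pseudo-Anosov, then $\rr'=\pm\rr$, and $\beta'$ has a pseudo-Anosov level $\beta_j'$ with $d'_{j-1}=d_{i-1}$ and $d_j'=d_i$. There is a bijection $\Psi:\cO\to\cO'$ between their good orbits such that $T_\gamma$ and $T_{\Psi\gamma}$ are homologous in $X\setminus T$. Any finite set of the oriented tori $T_\gamma$ is carried to the corresponding $T_{\Psi\gamma}$ by an orientation-preserving diffeomorphism of $X$.
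\end{lemma}

\begin{proof}
Take $d=d_{i-1}$. Given a finite set $\cP_0$ of primes, let $\cA$ be the set of good orbits of $\phi_i$ with these periods. Put $\cP=\cP_0\cup\{n\}$ with $n$ large. We claim that every reduction of $\cM(J_0)$ contains $\cA\cup\cS_n$.

Otherwise, consider the first step that deletes some $\gamma\in\cA\cup\cS_n$. Everything deleted in that step has the same period and the same $\mu$ as $\gamma$. So the orbits used in Lemma~\ref{lem:separate} are all present and are not deleted. By \eqref{eq:class}, part (1) of that lemma rules out a multiple cluster and part (2) rules out a twin. This proves the claim.

Let $j$ be the index with $d'_{j-1}\mid d$ and $d'_j\nmid d$. By Lemma~\ref{lem:test}, $\cS_n$ contains two orbits with $\mu\equiv1$ and $\mu\equiv2$ modulo $k$. By Lemma~\ref{lem:reduce} their tori are isotopic to members of $\cM(J_1)$, so $\beta'_j$ is pseudo-Anosov. The difference of their classes is $(k/d_i)\rr$ times an integer prime to $k$, and it is also a multiple of $(k/d_j')\rr'$. Therefore $\rr'=\pm\rr$ and $d_i\mid d_j'$.

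Exchanging the two braids gives an index $l$ with $d_{l-1}\mid d'_{j-1}\mid d_{i-1}$ and $d_i\mid d'_j\mid d_l$. This forces $l=i$, so all these divisibilities are equalities.

The claim now applies to both $J_0$ and $J_1$. The isotopy of Lemma~\ref{lem:reduce} preserves periods. It therefore gives a bijection with the required properties between the good orbits with periods in $\cP_0$. There are finitely many such bijections for each $\cP_0$, and a diagonal argument gives $\Psi$.
\end{proof}

Linking numbers cannot distinguish the two alternatives of Theorem~\ref{thm:rigid}. We exclude the second by means of the two-step nilpotent quotient of the link group, which carries Milnor's triple linking numbers.

\begin{theorem}\label{thm:level}
In Lemma~\ref{lem:match}, suppose that $\rr'=\rr$. Then there is an integer $e$ such that $\beta_j'$ is conjugate to $\beta_i\theta^e$ and $\ff_i=\ff_j'+ek_i\rr_i$.
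\end{theorem}

\begin{proof}
For $z\in\cZ$, the divisibility of the class of $S^1\times z$ in $H_2(X\setminus T_\delta)$ is $|\lk(z,\delta)|$. Its class in $H_2(X\setminus T)$ is $\lk(z,P_i)\rr_i$. So Theorem~\ref{thm:rigid} applies to $\Psi$.

If $\Theta$ preserves orientation, then $\beta_j'$ is conjugate to some $\beta_i\theta^e$, and $\mu'(\Psi\gamma)=\mu(\gamma)+ek_i|\gamma|$. Comparing the classes of $T_\gamma$ and $T_{\Psi\gamma}$ gives the formula for $\ff_i$. It remains to derive a contradiction when $\Theta$ reverses both orientation and time.

Choose twenty nonsingular periodic orbits $c_1,\dots,c_{20}$ of $\phi_i$, and a bump at a point of each that does not link the other nineteen. Let $L$ be the set of at most $80$ orbits in these bumps. Let $\pi$ be the fundamental group of $V_{i-1}\setminus L$ with $\partial V_{i-1}$ collapsed to a point. The space $\mathcal H=H_1(\pi;\qq)$ is spanned by meridians and has dimension $|L|-1$. The classes of the $c_s$ are independent in it. Counting Euler characteristics gives $\dim H_2(\pi;\qq)\leq|L|-1$. Let $\mathfrak n$ be the Lie algebra of the rational two-step nilpotent quotient of $\pi$. Then $[\mathfrak n,\mathfrak n]$ is the quotient of $\bigwedge^2\mathcal H$ by the image of $H_2(\pi;\qq)$.

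The group $\pi$ is obtained from $\pi_1(X\setminus(S^1\times L))$ by killing the fundamental group of $X\setminus(S^1\times V_{i-1})$. The latter has finite abelianization, so it has trivial image in any torsion-free nilpotent group. Thus $\mathfrak n$ is determined by the complement of $S^1\times L$ in $X$.

Take a rectangle $R$ disjoint from $L$. Connections from $R$ to itself define elements of $\pi$, and composition corresponds to multiplication. Choose such connections $v_1,\dots,v_{20}$, with $v_s$ lingering at $c_s$ for so long that their classes in $\mathcal H$ are independent. Let $v_0$ consist of a still longer stay at $c_1$ and a steering connection. Choose it so that the product of $v_0,\dots,v_{20}$ is a good orbit and has nonzero class $u\in\mathcal H$. The products in all other orders are then good orbits with the same class. Call these finitely many orbits the \emph{product orbits}.

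Apply Lemma~\ref{lem:match} to $L$ together with the product orbits. This gives an isomorphism $\mathfrak n\to\mathfrak n'$ that preserves the homology classes of the meridians. The homeomorphism $\Theta$ gives another one, which negates them. Composing one with the inverse of the other, we get an automorphism $\kappa$ of $\mathfrak n$ that is $-1$ on $\mathcal H$. Hence $\kappa$ is the identity on $[\mathfrak n,\mathfrak n]$.

For a product orbit $\delta$, the image of $\pi_1(T_\delta)$ in $\pi$ is generated by $\delta$. So $\kappa$ sends $\delta$ to a conjugate of $\delta^{\pm1}$, and the sign is negative because $u\neq0$. Thus
\[
\kappa(\log\delta)\equiv-\log\delta\pmod{[u,\mathfrak n]}.
\]
If two products differ by exchanging adjacent factors $v_s$ and $v_t$, their logarithms differ by $[v_s,v_t]$. It follows that $2[v_s,v_t]\in[u,\mathfrak n]$ for all $s,t$. So the $190$ independent elements $v_s\wedge v_t$, $1\leq s<t\leq20$, lie in the sum of $u\wedge\mathcal H$ and the image of $H_2(\pi;\qq)$. That sum has dimension less than $160$, a contradiction.
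\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:moves} and \ref{lem:blow}, it remains to show that (1) implies (3). Replacing $\beta'$ by its inverse, as in Lemma~\ref{lem:moves}, changes the sign of $\rr'$. If there is a pseudo-Anosov level, use this to arrange $\rr'=\rr$.

Lemma~\ref{lem:match} matches the pseudo-Anosov levels of the two braids. By Theorem~\ref{thm:level} and \eqref{eq:twist}, matched levels contribute equal factors to \eqref{eq:splice}. Cancelling them in Lemma~\ref{lem:sw} leaves
\[
\prod_{\beta_i\text{ periodic}}\frac{1-u_i^{k_i}}{1-u_i}
=\prod_{\beta'_j\text{ periodic}}\frac{1-(u'_j)^{k'_j}}{1-u'_j}.
\]
By induction on degree, a product $\prod(1-u)^{a_u}$ over classes $u\in\Lambda$ of positive degree determines its exponents. No cancellation occurs within either side. Indeed, by degrees the only possible coincidence is between the classes $k_iu_i$ and $u_{i+1}$. It would give $q_{i+1}=k_ik_{i+1}q_i$, whereas $q_{i+1}$ is prime to $k_{i+1}$. So the sets $\{u_i\}$ and $\{u_j'\}$ agree.

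Thus the two braids have the same numbers $d_i$ and the same types of levels, and $u_i=u_i'$ at the periodic levels. If there is only one level and it is periodic, the braids are cables related by a recabling, and we are done. If all levels are periodic and $r\geq2$, then $u_2-k_1u_1$ is a nonzero multiple of both $\rr$ and $\rr'$. So we can again arrange $\rr'=\rr$.

The first level now shows that $\ff=\ff'+s\rr$ for some integer $s$. Substitute this into $\ff_i=\ff_i'+e_ik_i\rr_i$ at the pseudo-Anosov levels, and into $u_i=u_i'$ at the periodic ones. In both cases
\begin{equation}\label{eq:levels}
\beta_i'\ \text{is conjugate to}\ \beta_i\theta^{e_i},\qquad e_i=s\,d_{i-1}^2/k .
\end{equation}
At a periodic level $e_i$ may be fractional, and \eqref{eq:levels} means $q_i'=q_i+k_ie_i$.

If $\beta_1$ is periodic, put $(l,q,q')=(k_1,q_1,q_1')$. Otherwise put $(l,q,q')=(1,0,e_1)$. In both cases $\hat\beta=C_{l,q}(\alpha)$ for some $\alpha$, and $s=(q'-q)k/l$. The radial framing of $C_{l,q}$ differs from its zero framing by $lq$. So recabling from $q$ to $q'$ adds $l(q'-q)$ full twists to the zero-framed pattern. At a level $i$ inside that pattern it adds
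\[
l(q'-q)(d_{i-1}/l)^2=s\,d_{i-1}^2/k
\]
full twists. By \eqref{eq:levels}, the result is conjugate to $\beta'$.
\end{proof}

\begin{remark}\label{rem:mirror}
Complex conjugation of a real model of $(X,F)$, together with Lemma~\ref{lem:framing}, shows that a braid and its mirror image give tori related by a diffeomorphism. They need not be equivalent. Pseudo-Anosov conjugacy classes in $B_3/\langle\theta\rangle=PSL_2(\zz)$ are cyclic words in $\mathsf R=\sigma_1$ and $\mathsf L=\sigma_2^{-1}$. Mirroring exchanges the two letters, and inversion exchanges them and reverses the word. The connected braid $\mathsf{RLR}^2\mathsf L^2$ is conjugate to its inverse but not to its mirror image.
\end{remark}

\section{Generalization to Other Symplectic 4-Manifolds}\label{sec:general}

The pseudo-Anosov part of the argument needs little information about the ambient manifold.

\begin{theorem}
Let $F$ be a framed symplectic torus in a closed simply connected symplectic $4$-manifold, with $[F]$ primitive and $[F]^2=0$. Let $\beta,\beta'$ be connected braids, with $\beta$ pseudo-Anosov. If $T_\beta$ and $T_{\beta'}$ are equivalent, then $\beta'$ is conjugate to $\beta^{\pm1}\theta^e$ for some $e$.
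\end{theorem}

\begin{proof}
Equation \eqref{eq:class}, Lemmas~\ref{lem:model}--\ref{lem:match} and Theorem~\ref{thm:level} use only these hypotheses on $(X,F)$. Apply them to the single level of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ten}]
Write $X_n=\cpk\#n\cpkk$. By \cite{ll}, its symplectic form is unique up to deformation and diffeomorphism.

Let $n\geq10$, and blow up $X\#\cpkk$ a further $n-10$ times away from the tori $\tilde T_\beta$. After a diffeomorphism, $\omega$ is a deformation of the resulting form. The light cone lemma gives $\omega([F])>0$, so $\omega(k[F]-[E])>0$ for some $k\geq3$. By \cite[Theorem 1.3]{dlw}, when $b_2^+=1$ a connected symplectic surface is smoothly isotopic to a symplectic surface for any deformation of the form that gives its class positive area. So all the $\tilde T_\beta$ with $\beta\in B_k$ are smoothly isotopic to $\omega$-symplectic tori.

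Form the sum of $(X_n,\tilde T_\beta)$ with $(X_8,C)$, where $C$ is the proper transform of a cubic and has square $1$. The loops used in Lemma~\ref{lem:framing}, now with eight points, and complex conjugation realize all changes of the gluing. So the sum depends only on the diffeomorphism type of $(X_n,\tilde T_\beta)$. A blow-up on the gluing surface can be moved from one summand to the other without changing the diffeomorphism type \cite[Lemma 5.1]{gompf}. Hence the sum is $Y_\beta\#(n-10)\cpkk$.

By \eqref{eq:sw} and the blow-up formula, the sum of the absolute values of the coefficients of $\Delta_\beta$ is therefore a smooth invariant of $(X_n,\tilde T_\beta)$. For $\beta=\sigma_1^{2j+1}\sigma_2\cdots\sigma_{k-1}$, the Burau matrices at $t=-1$ are products of transvections, and the trace is a linear function of $j$ with slope $\pm2$. So the invariant takes infinitely many values.

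Now let $n\leq9$, and let a symplectic torus $T$ represent a primitive class $A=aH-\sum m_iE_i$, written in a standard basis with $c_1=3H-\sum E_i$. The line, ruling and exceptional classes have genus zero $J$-holomorphic representatives for a $J$ preserving $T$, so they pair nonnegatively with $A$. Cremona transformations therefore bring $A$ to the form $m_1\geq m_2\geq\dots\geq0$ with $a\geq m_1+m_2+m_3$. Let $j$ be the number of nonzero $m_i$, and put $D_j=3H-E_1-\dots-E_j$. The adjunction formula reads $A\cdot(A-D_j)=0$.

For $j\leq2$ its only nonzero solutions are $D_j$ and the imprimitive class $2(2H-E_1-E_2)$. For $j\geq3$, both $A$ and $A-D_j$ are nonnegative combinations of $H$, $H-E_1$, $2H-E_1-E_2$, $D_3,\dots,D_j$. These lie in the closed forward cone, so the light cone lemma makes $A$ a multiple of $D_j$. In all cases $A=D_j$.

For generic $J$ preserving $T$, the classes $E_{j+1},\dots,E_n$ are represented by disjoint exceptional spheres that miss $T$. Blowing them down leaves an anticanonical torus in $X_j$. By Theorem~\ref{thm:lm} this pair is unique up to diffeomorphism. So any two symplectic tori in the class $A$ are related by a diffeomorphism of $X_n$.
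\end{proof}

\end{document}
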